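# Local universality across the Hermitian–non-Hermitian crossover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local eigenvalue statistics of complex elliptic, real elliptic and complex symmetric random matrices agree asymptotically, in law, with those of the corresponding Gaussian ensembles. The theorem holds for every degree of non-Hermiticity, which may depend arbitrarily on the dimension, and at every point of the bulk or edge. The entries may be discrete, and only two moments are matched. This proves the universality of the weakly non-Hermitian limits predicted by Fyodorov, Khoruzhenko and Sommers, for dense matrices whose entries have all moments. In particular, the integro-differential Painlevé laws of Bothner and Little are universal. The proof is a direct comparison argument. It uses neither Dyson Brownian motion nor a formula for correlation functions.

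## 1. Introduction

### 1.1 Previous results

The elliptic Ginibre ensembles interpolate between the Ginibre ensembles ($\tau=0$) and the Hermitian Gaussian ensembles ($\tau=1$). New local statistics appear in the bulk when $1-\tau\asymp N^{-1}$ [FKS, Ef], and at the edge when $1-\tau\asymp N^{-1/3}$ [Be, AP]. Bothner and Little [BL1, BL2] expressed the resulting laws of real-part spacings and of the rightmost eigenvalue through integro-differential Painlevé functions.

Fyodorov, Khoruzhenko and Sommers [FKS] argued heuristically that the weakly non-Hermitian limit does not depend on the entry distribution. The best rigorous results known to me are the following.

* **Weak non-Hermiticity.** Osman [O1] proved universality of the bulk correlation functions for complex matrices whose Hermitian and anti-Hermitian parts are independent and have sufficiently smooth entry densities. Akemann, Cikovic and Venker [ACV] treated trace-constrained Gaussian ensembles. These results do not cover discrete entries, real matrices or the edge.
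* **Fixed $0<\tau<1$.** For general entry pairs, the elliptic law is known on global and mesoscopic scales [NO, AK].
* **Independent entries ($\tau=0$).** Universality was proved under four-moment matching in [TV], at the edge in [CES], and in the bulk in [MO, O2, DY, O3].
* **Wigner matrices ($\tau=1$).** Fixed-energy universality is due to [BEYY]. Bourgade and Huang [BH] recently reproved it by loop equations.
* **Complex symmetric matrices (class AI†).** The Gaussian mean density was computed in [AFS], and its crossover to the Ginibre class in [CM]. Those papers support universality numerically, and [CM] states it as a conjecture.

We prove one theorem that covers all these regimes.

### 1.2 The model

For $Z\in\mathbb C^{N\times N}$ and $e=\{i,j\}$, call $Z_e=(Z_{ij},Z_{ji})$ a *block*. The case $i=j$ is allowed. A random matrix $Z$ is **admissible** if:

1. its blocks are independent and centred;
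2. $\mathbb E|\sqrt N Z_{ij}|^p\le C_p$ for every $p$;
3. the four real coordinates of each off-diagonal block are uncorrelated and have variance $1/(2N)$.

The blocks need not be identically distributed, and the diagonal may vanish. The complex Ginibre matrix $Z^{\rm g}$, with entry variance $1/N$, is admissible.

Let $\tau=\tau_N\in[0,1]$ be arbitrary, and choose $a\ge b\ge0$ with $a^2+b^2=1$ and $2ab=\tau$. With $\Re$ taken entrywise, consider
$$
\text{(C)}\ \ \mathcal X_0(Z)=aZ+bZ^*,\qquad
\text{(R)}\ \ \mathcal X_0(Z)=\sqrt2\,\Re(aZ+bZ^{\mathsf T}),\qquad
\text{(S)}\ \ \mathcal X_0(Z)=aZ+bZ^{\mathsf T}.
$$
For $Z=Z^{\rm g}$, these are the complex elliptic Ginibre ensemble, the real elliptic Ginibre ensemble, and the ensemble of [CM]. The last is complex symmetric at $\tau=1$.

We also allow small perturbations. Fix $\kappa\in(0,1/2)$, and let
$$\mathcal X(Z)=c_1Z+c_2Z^*+c_3Z^{\mathsf T}+c_4\overline Z,$$
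where the complex coefficients are within $N^{-\kappa}$ of those of one of the maps $\mathcal X_0$. Put
$$X=\mathcal X(Z),\qquad X^{\rm g}=\mathcal X(Z^{\rm g}).$$

For example, (C) contains $\sqrt{(1+\tau)/2}\,H_1+i\sqrt{(1-\tau)/2}\,H_2$, where $H_1,H_2$ are uncorrelated complex Wigner matrices with jointly independent blocks and the off-diagonal second moments of the GUE. The three-parameter model $(S_1+iuA_1)+iv(S_2+iwA_2)$ of [FKS], with $u,v=O(N^{-1/2})$ and $w=O(1)$, is a perturbation of (R) at $\tau=1$.

### 1.3 Results

Let $z=z_N$ be a bounded sequence, and let $\mathbb D$ be the unit disc. A family of $J\le N^{o(1)}$ discs $D(z_j,\ell_j)$ is **microscopic** at $z$ if:

* every $D(z_j,3\ell_j)$ lies in $D(z,N^{-\kappa})$;
* for each $\epsilon>0$, the probability that $X^{\rm g}$ has more than $N^\epsilon$ eigenvalues in $\bigcup_jD(z_j,3\ell_j)$ tends to zero.

This condition concerns only the Gaussian matrix.

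**Theorem 1.** *Let $Z$ be admissible. Given a microscopic family of discs, let*
$$f(\lambda)=\sum_{j\le J}f_j\Big(\frac{\lambda-z_j}{\ell_j}\Big),\qquad f_j\in C_c^2(\mathbb D;\mathbb R),\qquad \max_j\|f_j\|_{C^2}\le N^{o(1)}.$$
*Then, for every bounded Lipschitz function $F$,*
$$\mathbb E F\Big(\sum_i f(\lambda_i(X))\Big)-\mathbb E F\Big(\sum_i f(\lambda_i(X^{\rm g}))\Big)\longrightarrow0 .$$

**Corollary 2 (every local limit is universal).** *Let $z_N$ be bounded, and let $\ell_N\le N^{-c}$ for some $c>0$. If the point process $\sum_i\delta_{(\lambda_i-z_N)/\ell_N}$ converges in law for $X^{\rm g}$, then it converges to the same limit for $X$.*

Indeed, decrease $\kappa$ below $c$. By tightness, each disc $D(z_N,r\ell_N)$ is then microscopic. Convergence in law of all smooth compactly supported linear statistics implies convergence of the point process.

For the next result, let $E_\sigma(s)$ be the Fredholm determinant, on $L^2((0,s)\times\mathbb R)$, of the kernel
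$$K_\sigma(w,w')=\frac{e^{-((\Im w)^2+(\Im w')^2)/(2\sigma^2)}}{2\pi^{3/2}\sigma}\int_{-\pi}^{\pi}e^{-\sigma^2u^2}\cos\big(u(w-\overline{w'})\big)\,du .$$
The generalized Gaudin–Mehta distribution of [BL1] is $\wp(s,\sigma)=1+E_\sigma'(s)$. Let $F_\sigma$ be Bender's distribution [Be], whose Painlevé formula is [BL2, Theorem 1.4].

**Corollary 3 (the Bothner–Little laws are universal).** *Let $X=aZ+bZ^*$ with $Z$ admissible, and let $\sigma>0$.*

*(a) Let $\lambda_0\in(-2,2)$, $\varrho=\sqrt{4-\lambda_0^2}/(2\pi)$ and $\tau=1-\sigma^2/(N\varrho^2)$. Order the numbers $x_i=N\varrho(\Re\lambda_i-\lambda_0)$ increasingly. For every $s>0$,*
$$\mathbb P\big(\text{no }x_i\in(0,s)\big)\to E_\sigma(s),\qquad
\mathbb E\,\#\{i:x_i\in[0,1],\ x_{i+1}-x_i>s\}\to1-\wp(s,\sigma).$$

*(b) If $N^{1/6}\sqrt{1-\tau}\to\sigma$, then for every $x$,*
$$\mathbb P\big(N^{2/3}(\max_i\Re\lambda_i-1-\tau)\le x\big)\to F_\sigma(x).$$

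The new cases include weak non-Hermiticity with discrete entries, for real matrices and at the edge. They also include the whole range $N^{-1}\ll1-\tau<1$ and the complex symmetric family. At the endpoints of (C) and (R), we obtain new proofs of known universality statements.

Our conclusion is convergence in law. We do not prove the uniform integrability needed to deduce convergence of correlation functions. The sparse and invariant ensembles also discussed in [FKS] are not covered.

### 1.4 Method

Interpolate between $Z$ and $Z^{\rm g}$. The usual obstacle is the fourth cumulant, whose contribution is of order one by power counting. We remove it in two steps.

First, finitely many rows and columns can be made Gaussian at negligible cost. Orthogonal invariance in those coordinates identifies the fourth-cumulant term as the response to deformations $Z\mapsto Z+P(Z)/N$, with $P$ a polynomial.

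Second, local statistics do not respond to these deformations. A deformation of the form $X-z\mapsto(X-z)(1+B/N)$ barely moves the eigenvalues near $z$. Every polynomial deformation is close to one of this form in a Gaussian Sobolev norm.

We use Girko's Hermitization, Lindeberg replacement as in [TV], and the cumulant expansion [KKP]. The cancellation of the fourth cumulant is related in spirit to the edge identities of [LS] and the loop equations of [BH]. The logarithmic cutoff in Section 4 follows the idea of the Mermin–Wagner argument.

## 2. Resolvent bounds

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O_p(N^{-p})$ for every $p$. We write $\xi\prec\xi'$ if $|\xi|\le N^\epsilon\xi'$ w.o.p. for every $\epsilon>0$. All estimates are uniform over admissible matrices with given moment bounds. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\rm HS}$ and $\|\cdot\|_{\rm tr}$.

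We use two standard facts.

* A Hermitian Wigner matrix $H$, with off-diagonal variance $1/N$ and the moment bounds above, satisfies $\|H\|\le2+N^{-1/2}$ w.o.p. [BK, Section 2]. Applied to $(Z+Z^*)/\sqrt2$ and $(Z-Z^*)/(i\sqrt2)$, this shows that every moment of $\|Z\|$ is bounded.
* For independent centred pairs $(x_k,y_k)$ with bounded moments, and coefficients independent of them, two applications of Burkholder's inequality give
$$\sum_{k,l}a_{kl}(x_ky_l-\mathbb Ex_ky_l)\prec\Big(\sum_{k,l}|a_{kl}|^2\Big)^{1/2}.\tag{2.1}$$

Let $\zeta$ range over a fixed bounded set. Write $Y=X-\zeta$, with singular values $s_k$, and define
$$\mathcal H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G=(\mathcal H-i\eta)^{-1},\qquad v(\eta)=\frac1N\sum_k\frac{\eta}{s_k^2+\eta^2}.$$
We write $|G|=(\mathcal H^2+\eta^2)^{-1/2}$, and $G^{11},\dots,G^{22}$ for the $N\times N$ blocks of $G$.

**Lemma 4.** *Fix $\epsilon\in(0,1)$. W.o.p., for all $\zeta$ and all $\eta\ge N^{-1+\epsilon}$,*
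$$v(\eta)\le2,\qquad \max_x|G|_{xx}\le C\log^2N.$$

*Proof.* The claim is trivial for $\eta\ge1$. Regroup $G$ into $2\times2$ blocks $G_{ij}$, and put
$$h_{ij}=\begin{pmatrix}0&X_{ij}\\ \overline{X_{ji}}&0\end{pmatrix},\qquad
M=\frac1N\sum_iG_{ii}=\begin{pmatrix}iv&m\\ \bar m&iv\end{pmatrix}.$$
Let $\alpha=N\mathbb E|X_{12}|^2=1+o(1)$ and $\beta=N\mathbb EX_{12}X_{21}$. Schur's formula gives
$$-G_{ii}^{-1}=Q+\mathcal E_i,\qquad Q=\begin{pmatrix}i(\eta+\alpha v)&\zeta+\beta\bar m\\ \bar\zeta+\bar\beta m&i(\eta+\alpha v)\end{pmatrix}.$$
The error $\mathcal E_i$ consists of $-h_{ii}$, the fluctuation of $\sum_{k,l\ne i}h_{ik}G^{(i)}_{kl}h_{li}$, and the cost of replacing the resolvent $G^{(i)}$ of the minor by $G$. The last is $O(1/(N\eta))$, since $G-G^{(i)}$ has rank at most two. Using (2.1) and $\|G\|_{\rm HS}^2=2Nv/\eta$, we get
$$\|\mathcal E_i\|\prec N^{-1/2}+\sqrt{v/(N\eta)}+1/(N\eta).$$
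By a net argument, w.o.p. $\|\mathcal E_i\|\le N^{-\epsilon/3}\sqrt{1+v}$ for all $i$, $\zeta$ and $\eta\in[N^{-1+\epsilon},1]$.

Suppose that $\Lambda:=\max_i\|G_{ii}\|\le N^{\epsilon/10}$ on $[\eta,1]$. On this interval, $\|QG_{ii}+1\|\le1/2$, and hence $\|QM+1\|\le1/2$. Both $Q$ and $M$ are scalar multiples of unitary matrices. Therefore
$$\tfrac12\le\|Q\|\|M\|\le\tfrac32,\qquad \|Q\|\Lambda\le\tfrac32 .$$
It follows that $\alpha v^2\le3/2$ and $\Lambda\le3\|M\|$.

Functional calculus gives
$$|G(\eta)|\le C\sum_{j\ge0}\Im G(2^j\eta).\tag{2.2}$$
Since also $v(\eta')\le1/\eta'$, we obtain $\|M\|\le N^{-1}\|G\|_{\rm tr}\le C\log N$. Thus $\Lambda\le C\log N$ on $[\eta,1]$, which improves the supposition. By continuity from $\eta=1$, this bound holds down to $N^{-1+\epsilon}$. The diagonal entries of (2.2) give the second assertion. ∎

Define
$$L(\zeta,\eta)=\tfrac12\log\det(Y^*Y+\eta^2).$$
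Fix a small $\epsilon>0$. A **local observable** is a function
$$\Phi(Z)=F\Big(\int L\,d\nu\Big).$$
Here $F$ is fixed, smooth, and bounded together with all its derivatives. The real signed measure $\nu=\nu_N$ is supported on $D(z,N^{-\kappa})\times[N^{-1-\epsilon},N^{-1}]$. It has **total mass zero** and total variation at most $N^\epsilon$. Note that $\Phi(OZO^{\mathsf T})=\Phi(Z)$ for real orthogonal $O$.

**Proposition 5.** *If $\epsilon$ is small enough in terms of $\kappa$, then $\mathbb E\Phi(Z)-\mathbb E\Phi(Z^{\rm g})\to0$ for every local observable.*

We prove this in Sections 3 and 4. Write $O_*(x)$ for $O(N^{C\epsilon}x)$, with $C$ an absolute constant.

On the support of $\nu$, we have $|G(\eta)|\le N^{2\epsilon}|G(N^{-1+\epsilon})|$. Also $|G_{xy}|^2\le|G|_{xx}|G|_{yy}$. Hence, w.o.p.,
$$\max_{x,y}|G_{xy}|=O_*(1),\qquad \|G\|\le\|G\|_{\rm tr}=O_*(N).\tag{2.3}$$
By the resolvent identity, the entry bound persists if boundedly many entries of $Z$ are changed by at most $N^{-1/4}$.

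The $k$th derivative of $L$ is a sum of terms $\pm\frac12\Re\operatorname{tr}(G\Delta_1\cdots G\Delta_k)$, where the $\Delta_r$ are variations of $\mathcal H$. Thus, w.o.p.,
$$\partial^\alpha\Phi=O_*(1)\qquad(|\alpha|\le10)\tag{2.4}$$
for derivatives in the real coordinates of $Z$, also after such changes. For arbitrary matrix directions,
$$D\Phi[U]=O_*(N\|U\|),\qquad D^2\Phi[U,U']=O_*(N^2\|U\|\|U'\|).\tag{2.5}$$
All these derivatives have deterministic bounds polynomial in $N$. Exceptional events are therefore negligible in the expectations below.

## 3. Reduction to polynomial deformations

A *letter* is one of the four real matrices $\Re Z$, $\Re Z^{\mathsf T}$, $\Im Z$, $\Im Z^{\mathsf T}$, with real and imaginary parts taken entrywise. For a letter $A$, let $\partial^A_{ij}$ be the derivative in the coordinate $A_{ij}$. For a real matrix $P$, define $P^{[A]}\in\{P,P^{\mathsf T},iP,iP^{\mathsf T}\}$ by
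$$D\Phi[P^{[A]}]=\sum_{i,j}P_{ij}\,\partial^A_{ji}\Phi .$$
Let $\mathcal P$ be the finite set of matrix functions $P^{[A]}$, where $P$ is one of
$$1,\qquad A_1,\qquad A_1A_2A_3-\omega_{12}A_3-\omega_{23}A_1 .$$
Here $A,A_1,A_2,A_3$ are letters, and $\omega_{rs}=N\,\mathbb E[(A_r)_{12}(A_s)_{21}]$. Set
$$\Gamma(Z)=\max_{P\in\mathcal P}\frac1N\big|\mathbb E D\Phi[P]\big|+\max_{P,P'\in\mathcal P}\frac1{N^2}\big|\mathbb E D^2\Phi[P,P']\big|,$$
with all derivatives and polynomials evaluated at $Z$.

Take $Z^{\rm g}$ independent of $Z$. The matrices $Z_t=\sqrt{1-t}\,Z+\sqrt t\,Z^{\rm g}$ are admissible, uniformly in $t$.

**Proposition 6.** *For $0<t<1$,*
$$\Big|\frac d{dt}\mathbb E\Phi(Z_t)\Big|\le C\,\Gamma(Z_t)+O_*(N^{-1/2}).$$

*Proof.* Let $\nabla_e$ be the gradient in the block $e$. The derivative equals
$$\tfrac12\sum_e\mathbb E\big[(t^{-1/2}Z^{\rm g}_e-(1-t)^{-1/2}Z_e)\cdot\nabla_e\Phi(Z_t)\big].$$
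Use the cumulant expansion through order four for off-diagonal blocks, and through order two for diagonal blocks. The chain rule cancels the singular prefactors. The off-diagonal second cumulants cancel each other. By (2.4), the absolute value is at most
$$C\max_i|\mathbb E\nabla_{\{i\}}^2\Phi|+C\max_{i\ne j}\Big(\sqrt N\,|\mathbb E\nabla_{\{i,j\}}^3\Phi|+|\mathbb E\nabla_{\{i,j\}}^4\Phi|\Big)+O_*(N^{-1/2}).\tag{3.1}$$
We bound these terms for an arbitrary admissible matrix, again called $Z$.

**Step 1: two Taylor expansions.** Let $\Psi$ be a coordinate derivative of $\Phi$ of order at most six. Suppose that two admissible matrices $Z,Z'$ have the same block laws, except for blocks meeting a set of at most eight indices.

Replace these $O(N)$ blocks one at a time, expanding to third order around zero in each. A diagonal block costs $O_*(N^{-1})$. For an off-diagonal block, the terms of order at most two cancel, and the remainder is $O_*(N^{-2})$. Restoring the block inside the third derivative costs another $O_*(N^{-2})$. Hence
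$$|\mathbb E\Psi(Z)-\mathbb E\Psi(Z')|\le CN^{-3/2}\sum_e|\mathbb E\nabla_e^3\Psi(Z^{(e)})|+O_*(N^{-1})=O_*(N^{-1/2}).\tag{3.2}$$
The sum is over the replaced off-diagonal blocks, and the $Z^{(e)}$ are admissible hybrids.

Next, let $x_1,\dots,x_r$, with $r\le3$, be real coordinates in distinct blocks $e_1,\dots,e_r$. Let $Z^\theta$ be obtained by multiplying block $e_s$ by $\theta_s$. Since the blocks are centred and independent,
$$\mathbb E[x_1\cdots x_r\Psi]=\int_{[0,1]^r}\mathbb E\big[x_1\cdots x_r\,D^r\Psi(Z^\theta)[Z_{e_1},\dots,Z_{e_r}]\big]\,d\theta=O_*(N^{-r}).\tag{3.3}$$
Replace $Z^\theta$ by $Z^0$, use independence, and restore $Z$. If all the blocks are off-diagonal, this gives
$$(2N)^r\,\mathbb E[x_1\cdots x_r\Psi]=\mathbb E\,\partial_{x_1}\cdots\partial_{x_r}\Psi+O_*(N^{-1/2}).\tag{3.4}$$

**Step 2: third derivatives.** Changing the signs of row $i$ and column $i$ preserves both admissibility and $\Phi$. It changes the sign of any derivative $\Psi$ in which the index $i$ occurs an odd number of times. For such a derivative, (3.2) gives $\mathbb E\Psi=O_*(N^{-1/2})$.

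Now take $\Psi$ to be a component of $\nabla^3_{\{i,j\}}\Phi$, and use the first bound in (3.2) for the same sign change. If $e=\{i,k\}$ with $k\ne j$, then $k$ occurs three times in $\nabla_e^3\Psi$. Its expectation is therefore $O_*(N^{-1/2})$. The single term $k=j$ is $O_*(1)$. We conclude that
$$\mathbb E\nabla^3_{\{i,j\}}\Phi=O_*(N^{-1}).\tag{3.5}$$

**Step 3: orthogonal invariance.** Fix letters $A_1,\dots,A_k$, with $k\in\{2,4\}$, and put
$$\mathcal T(\mathbf i)=\mathbb E\,\partial^{A_1}_{i_1i_2}\cdots\partial^{A_k}_{i_{2k-1}i_{2k}}\Phi .$$
For a pairing $\pi$ of $\{1,\dots,2k\}$, let $\delta_\pi(\mathbf i)$ be the indicator that paired indices agree. Call $\mathbf i$ *$\pi$-generic* if paired indices agree and there are no other coincidences. Let $\mathcal T_\pi$ be the average of $\mathcal T$ over the $\pi$-generic tuples. We claim that
$$\mathcal T(\mathbf i)=\sum_\pi\delta_\pi(\mathbf i)\,\mathcal T_\pi+O_*(N^{-1/2}).\tag{3.6}$$

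Take a set $I$ of eight indices, and replace all blocks meeting $I$ by Ginibre blocks. By (3.2), this changes $\mathcal T$ by $O_*(N^{-1/2})$. The new law is invariant under conjugation by the orthogonal group of $\mathbb R^I$. Hence the new tensor, restricted to $I^{2k}$, is invariant under that group.

By the first fundamental theorem for the orthogonal group [W], such a tensor has the form $\sum_\pi c_\pi\delta_\pi$. Its value at a $\pi$-generic tuple is $c_\pi$. Any two $\pi$-generic tuples lie in a common set of eight indices. Thus all $\pi$-generic values of $\mathcal T$ agree up to $O_*(N^{-1/2})$, and (3.6) follows.

Regard each derivative as an edge whose two ends are its indices. A pairing glues these edges into cycles. The diagonal second derivatives in (3.1) produce cycle types $(1,1)$ and $(2)$. For the off-diagonal fourth derivatives, each cycle alternates between $i$ and $j$, so only types $(2,2)$ and $(4)$ occur. By transposing letters, we may orient each cycle consistently.

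**Step 4: evaluation of the cycles.** Apply (3.4) to all but one edge of each cycle, and average over the indices. After relabelling the letters, we obtain the following values, with error $O_*(N^{-1/2})$:
$$
\begin{array}{c|l}
\text{type}&\mathcal T_\pi\\ \hline
(1,1)&N^{-2}\,\mathbb ED^2\Phi[1^{[A_1]},1^{[A_2]}]\\
(2)&2N^{-1}\,\mathbb ED\Phi[A_1^{[A_2]}]\\
(2,2)&4N^{-2}\,\mathbb ED^2\Phi[A_1^{[A_2]},A_3^{[A_4]}]\\
(4)&8N^{-1}\,\mathbb ED\Phi[\Pi^{[A_4]}]
\end{array}
$$
Here $\Pi_{il}=\sum_{j,k}(A_1)_{ij}(A_2)_{jk}(A_3)_{kl}$, with the sum restricted so that $i,j,k,l$ are distinct.

In the first three rows we have added non-generic tuples. For the first two rows, their contribution is negligible by (2.4) and (3.3). In the third row, there are $O(N^3)$ non-generic tuples with distinct blocks, each contributing $O_*(N^{-2})$ by (3.3). There are $O(N^2)$ tuples with equal blocks, each contributing $O_*(N^{-1})$. After multiplication by $N^{-2}$, both totals are $O_*(N^{-1})$.

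It remains to identify $\Pi$. Deleting the diagonal of a letter changes it by $\prec N^{-1/2}$ in norm. With the diagonals deleted, inclusion–exclusion gives
$$\Pi=A_1A_2A_3-\operatorname{diag}(A_1A_2)A_3-A_1\operatorname{diag}(A_2A_3)-\operatorname{diag}(A_1A_2A_3)+A_1\circ A_2^{\mathsf T}\circ A_3,$$
where $\circ$ is the entrywise product. By (2.1), $(A_rA_s)_{ii}-\omega_{rs}\prec N^{-1/2}$ and $(A_1A_2A_3)_{ii}\prec N^{-1/2}$. The last matrix has entries $\prec N^{-3/2}$. Hence, for the original letters,
$$\|\Pi-(A_1A_2A_3-\omega_{12}A_3-\omega_{23}A_1)\|\prec N^{-1/2}.$$
By (2.5), every relevant pairing satisfies $|\mathcal T_\pi|\le8\Gamma(Z)+O_*(N^{-1/2})$. Combine this with (3.1), (3.5) and (3.6). ∎

## 4. Polynomial deformations do not affect local statistics

A *field* is a smooth matrix function $V(Z)$ whose derivatives grow at most polynomially. Put $\langle Z\rangle=1+\|Z\|$. Below, $K\ge1$, and $d$ is an exponent that may change but stays bounded by an absolute constant.

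Call $V$ **$K$-tame** if $\|V\|\le K\langle Z\rangle^d$ and
$$DV[U]=\sum_rA_rU_rB_r,\qquad U_r\in\{U,U^*,U^{\mathsf T},\overline U\},\qquad\sum_r\|A_r\|\|B_r\|\le K\langle Z\rangle^d .$$
The elements of $\mathcal P$ are $C$-tame. The product of a $K$-tame and a $K'$-tame field is $2KK'$-tame.

Call $W$ **$K$-neutral** if there is a matrix function $B$ with
$$\|B\|\le K\langle Z\rangle^d,\qquad\|\mathcal X(W)-(X-z)B\|\le KN^{-\kappa}\langle Z\rangle^d .$$

All expectations in this section are evaluated at $Z_t$. With $x$ ranging over the real coordinates, define
$$[V]_0^2=\frac1N\mathbb E\|V\|_{\rm HS}^2,\qquad[V]_1^2=\frac1{N^2}\mathbb E\sum_x\|\partial_xV\|_{\rm HS}^2,\qquad |||V|||_t=t^{-1/2}[V]_0+[V]_1 .$$

We will split each polynomial into a neutral field and a field of small Sobolev norm. The next two lemmas bound these two contributions.

**Lemma 7.** *If $W$ is $K$-neutral and $\|U\|\le K\langle Z\rangle^d$, then*
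$$N^{-1}\mathbb E|D\Phi[W]|+N^{-2}\mathbb E|D^2\Phi[W,U]|=O_*(K^2N^{-\kappa}).$$

*Proof.* Regard $L$ as a function of an arbitrary complex matrix $X$. Then $DL[U]=\Re\operatorname{tr}(G^{21}U)$ and $G^{21}Y=1+i\eta G^{22}$. For any matrix $B$, it follows that
$$DL[(X-z)B]=\Re\operatorname{tr}B+\Re\operatorname{tr}\big[(i\eta G^{22}+(\zeta-z)G^{21})B\big].\tag{4.1}$$
The first term integrates to zero against $\nu$. By (2.3), the second is $O_*(N^{1-\kappa}\|B\|)$.

Differentiate (4.1) in a direction $U$, keeping $B$ fixed. The left side gives $D^2L[(X-z)B,U]+DL[UB]$. Therefore
$$|D^2L[(X-z)B,U]|\le C\|G\|_{\rm tr}\big(1+N^{-\kappa}\|G\|\big)\|B\|\|U\|=O_*(N^{2-\kappa}\|B\|\|U\|).$$
The remainder $\mathcal X(W)-(X-z)B$ is bounded directly using (2.3). The chain rule for $\Phi$ completes the proof. ∎

**Lemma 8.** *If $V,V'$ are $K$-tame, then*
$$N^{-1}|\mathbb ED\Phi[V]|\le C|||V|||_t,\qquad N^{-2}|\mathbb ED^2\Phi[V,V']|\le C|||V|||_t|||V'|||_t+O_*(K^2/N).$$

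*Proof.* Condition on $Z$, and view $\xi=\sqrt{2N}Z^{\rm g}$ as a standard Gaussian vector in $\mathbb R^{2N^2}$. Set $u(\xi)=\sqrt{2/(Nt)}\,V(Z_t)$, and define $u'$ similarly. Then
$$\partial_u\Phi=N^{-1}D\Phi[V],\qquad\mathbb E|u|^2=2[V]_0^2/t,\qquad\mathbb E\|\nabla u\|_{\rm HS}^2=[V]_1^2 .$$
Write $\nabla^*u=\xi\cdot u-\operatorname{div}u$. Gaussian integration by parts gives
$$\mathbb E\,\partial_u\Phi=\mathbb E[\Phi\nabla^*u],\qquad\mathbb E(\nabla^*u)^2=\mathbb E\big[|u|^2+\operatorname{tr}((\nabla u)^2)\big]\le2|||V|||_t^2 .$$
Since $\Phi$ is bounded, the first claim follows.

Direct differentiation gives
$$\partial_{u'}\nabla^*u=u\cdot u'+\operatorname{tr}(\nabla u\nabla u')+\nabla^*(\partial_{u'}u).$$
Integrate $\mathbb E\,\partial_u\partial_{u'}\Phi$ by parts twice, and integrate the term $\nabla^*(\partial_{u'}u)$ back once. The result is
$$
\begin{aligned}
N^{-2}\mathbb ED^2\Phi[V,V']={}&\mathbb E\Big[\Phi\big(\nabla^*u\,\nabla^*u'-u\cdot u'-\operatorname{tr}(\nabla u\nabla u')\big)\Big]\\
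&-N^{-2}\,\mathbb ED\Phi\big[DV[V']+DV'[V]\big].
\end{aligned}
$$
Apply Cauchy–Schwarz to the first line and (2.5) to the second. ∎

**Lemma 9.** *There is an absolute constant $m$ with the following property. For $P\in\mathcal P$ and $\delta\in(0,1)$, one can write $P=V+W$, where $V,W$ are $K$-tame and $W$ is $K$-neutral. The decomposition can be chosen to satisfy whichever one of the following we wish:*

*(i) $K=K(\delta)$, and $[V]_0+[V]_1\le\delta$ for all large $N$;*

*(ii) $K\le C\delta^{-m}$, $[V]_0\le C\delta$ and $[V]_1\le C\delta^{-m}$, provided that $\delta^m\ge N^{-1/2}$.*

*Proof.* **A cutoff.** Let $Y=\mathcal X_0(Z)-\zeta$, with $\zeta\in\{z,\bar z\}$. Choose $\eta\le1$ and $n\ge1$, put $\eta_j=2^{1-j}\eta$, and assume $\eta_n\ge N^{-1/2}$. Define
$$S=\frac1n\sum_{j=1}^n\eta_j^2(YY^*+\eta_j^2)^{-1},\qquad T=\frac1n\sum_{j=1}^nY^*(YY^*+\eta_j^2)^{-1}.$$
Then $1-S=YT$, and both $S$ and $T$ are $C\eta_n^{-4}$-tame.

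The $j$th summand in $S$ lies between $0$ and $1$, and has trace $N\eta_jv(\eta_j)$. Lemma 4, applied to $\mathcal X_0$, gives w.o.p.
$$N^{-1/2}\|S\|_{\rm HS}\le C\sqrt\eta/n .\tag{4.2}$$

Write $G_j=G(\eta_j)$, so that $S=-\frac in\sum_j\eta_jG_j^{11}$. The derivative of $S$ is obtained by composing bounded maps with
$$\Theta:\Delta\longmapsto\frac1n\sum_j\eta_jG_j\Delta G_j .$$
The squared Hilbert–Schmidt norm of $\Theta$ is $n^{-2}\sum_{j,k}\eta_j\eta_k(\operatorname{tr}G_jG_k^*)^2$. By the resolvent identity,
$$\operatorname{tr}G_jG_k^*=2N\,\frac{v(\eta_j)+v(\eta_k)}{\eta_j+\eta_k}.$$
Hence, w.o.p.,
$$\frac1{N^2}\sum_x\|\partial_xS\|_{\rm HS}^2\le\frac C{n^2}\sum_{j,k}\frac{\eta_j\eta_k}{(\eta_j+\eta_k)^2}\le\frac Cn .\tag{4.3}$$

For $K$-tame fields $A,B$, it follows that
$$[ASB]_0\le CK^2\sqrt\eta/n,\qquad[ASB]_1\le CK^2/\sqrt n .\tag{4.4}$$
When the derivative falls on $S$, this uses (4.3). When it falls on $A$ or $B$, it uses (4.2) and the identity
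$$\sum_x\|A'U_xB'\|_{\rm HS}^2=2\|A'\|_{\rm HS}^2\|B'\|_{\rm HS}^2$$
for any real orthonormal basis $(U_x)$ of $\mathbb C^{N\times N}$. The bounds (4.4) also hold with $S^{\mathsf T}$ in place of $S$.

**Four insertions of the cutoff.** Let $\sharp$ mean $*$ in case (C), and $\mathsf T$ in cases (R) and (S). Put
$$Y_1=Y_3=\mathcal X_0(Z)-z,\qquad Y_2=Y_4=\mathcal X_0(Z)-\bar z,\qquad q=Y_1Y_2 .$$
Construct $S_r,T_r$ from $Y_r$, with parameters $(\eta^{(r)},n_r)$. Set
$$W'=qT_2T_1P,\qquad W=W'T_3^\sharp T_4^\sharp q^\sharp .$$
Telescoping gives
$$V:=P-W=S_1P+Y_1S_2T_1P+W'S_3^\sharp+W'T_3^\sharp S_4^\sharp Y_1^\sharp .\tag{4.5}$$

For every matrix $B$, we have $\mathcal X_0(qBq^\sharp)=q\mathcal X_0(B)q^\sharp$. In case (R), this holds because $q$ is real. Thus $\mathcal X_0(W)$ has the left factor $\mathcal X_0(Z)-z$. Since $\mathcal X-\mathcal X_0$ has norm at most $4N^{-\kappa}$, the field $W$ is neutral. All tameness and neutrality constants are at most $K_5$, where
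$$K_r=C\prod_{s<r}\big(2^{n_s}/\eta^{(s)}\big)^4 .$$
Moreover, (4.4) applies to the $r$th term of (4.5) with $K=K_r$, which depends only on the earlier parameters.

For (i), take $\eta^{(r)}=1$, and choose $n_1,\dots,n_4$ successively large.

For (ii), take $n_r=1$ and $\eta^{(r)}=\delta^{m_r}$, where $m_r=2+16\sum_{s<r}m_s$. Then $K_r^2\sqrt{\eta^{(r)}}\le C\delta$, and all the claims hold with $m=8\sum_{r\le4}m_r$. ∎

**Proof of Proposition 5.** Choose $\epsilon$ so small that the errors $O_*(N^{-\kappa})$ and $O_*(N^{-1/2})$ tend to zero.

For fixed $t>0$, Lemmas 7, 8 and 9(i) give
$$\limsup_{N\to\infty}\Gamma(Z_t)\le C(\delta t^{-1/2}+\delta^2t^{-1})$$
for every $\delta$. Thus $\Gamma(Z_t)\to0$.

For $t\ge1/N$, use Lemma 9(ii) with $\delta=t^{1/(2m+2)}$. Then $\delta^m\ge N^{-1/2}$ and $t^{-1/2}\delta=\delta^{-m}$. Consequently
$$\Gamma(Z_t)\le C\delta^{-2m}=Ct^{-m/(m+1)},$$
which is integrable on $(0,1)$. For $t<1/N$, (2.5) gives $\Gamma(Z_t)=O_*(1)$.

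By dominated convergence, $\int_0^1\Gamma(Z_t)\,dt\to0$. Integrating Proposition 6 completes the proof. ∎

## 5. Proof of Theorem 1

We now remove the regularization $\eta$. This requires an invertibility estimate only for the Gaussian matrix. The idea of exposing one row and column comes from [APSSS].

**Lemma 10.** *There is $\gamma\in(0,1)$ such that $\rho=N^{-1}\|(X^{\rm g}-\zeta)^{-1}\|_{\rm HS}$ satisfies $\mathbb E\rho^{2\gamma}\le N^{o(1)}$, uniformly for bounded $\zeta$.*

*Proof.* Write $\xi\preceq\xi'$ if $\mathbb P(\xi>t\xi')\le Ct^{-c}$ for all $t\ge1$, with constants independent of $N$. This relation is transitive and respects sums and products.

The Carbery–Wright inequality [CW] states that a nonzero polynomial $p$ of degree at most two in standard Gaussians satisfies $\mathbb P(|p|\le\delta\|p\|_{L^2})\le C\sqrt\delta$. Its Hermite expansion gives $\mathbb E|\nabla p|^2+\|\nabla^2p\|_{\rm HS}^2\le4\|p\|_{L^2}^2$. Hence
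$$|\nabla p|+\|\nabla^2p\|_{\rm HS}\preceq|p|.\tag{5.1}$$

Let $H$ be the symmetric part of $\Re Z^{\rm g}$. Then $Y=X^{\rm g}-\zeta=c_0H+A$, where $A$ is independent of $H$ and $|c_0|=|\sum_kc_k|\ge1/2$. In particular, $R=Y^{-1}$ exists almost surely. Put
$$R_s=R+R^{\mathsf T},\qquad x=Re_1,\qquad y=R^{\mathsf T}e_1 .$$

The polynomial $p=\det Y$ has degree at most two in $(H_{1k})_k$. We have $\partial p/\partial H_{11}=c_0pR_{11}$ and, for $k,l\ge2$,
$$\frac{\partial p}{\partial H_{1k}}=c_0p\,(R_s)_{k1},\qquad\frac{\partial^2p}{\partial H_{1k}\partial H_{1l}}=c_0^2p\,(xy^{\mathsf T}+yx^{\mathsf T}-R_{11}R_s)_{kl}.$$
The last matrix vanishes in its first row and column. Also $\|xy^{\mathsf T}+yx^{\mathsf T}\|_{\rm HS}\ge|x||y|$. The entries $H_{1k}$ have variance of order $1/N$, so (5.1), applied conditionally, gives
$$|R_se_1|\preceq\sqrt N,\qquad|x||y|\preceq N+|R_{11}|\,\|R_s\|_{\rm HS}.\tag{5.2}$$

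For a fixed matrix $B$ and a uniform real unit vector $e$, Carbery–Wright gives $\|B\|_{\rm HS}\preceq\sqrt N|Be|$. Markov's inequality gives $|e^{\mathsf T}Be|\preceq\|B\|_{\rm tr}/N$. The law of $Y$ is invariant under orthogonal conjugation. Therefore
$$\|R_s\|_{\rm HS}\preceq N,\qquad N\rho^2\preceq|x||y|,\qquad|R_{11}|\preceq\sum_k\frac1{Ns_k}\le\mathcal N(1+\rho),$$
where
$$\mathcal N=\sum_k(1+Ns_k)^{-1}.$$
Substitution in (5.2) yields $\rho^2\preceq(1+\mathcal N)(1+\rho)$, so $\rho\preceq1+\mathcal N$.

Lemma 4 gives $\mathcal N\prec1$, and deterministically $\mathcal N\le N$. Cauchy–Schwarz proves the claim for sufficiently small $\gamma$. ∎

Fix $\epsilon$ as in Proposition 5, and put $\eta=N^{-1-\epsilon}$ and $\theta=\gamma\epsilon$. Write
$$L_j(w,\eta)=L(z_j+\ell_jw,\eta),\qquad r_j(w)=L_j(w,\eta)-L_j(w,0)=\tfrac12\sum_k\log(1+\eta^2/s_k^2)\ge0 .$$
Girko's formula is
$$\sum_if(\lambda_i)=\frac1{2\pi}\sum_j\int\Delta f_j(w)L_j(w,0)\,d^2w.\tag{5.3}$$
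Since $\int\Delta f_j=0$, Proposition 5 applies to the right side once $0$ is replaced by $\eta$. Also, a bounded Lipschitz $F$ can be approximated uniformly by smooth functions with bounded derivatives. It therefore suffices to show, for both matrices, that with probability tending to one
$$\max_j\int_{\mathbb D}r_j\le CN^{-\theta/10}.\tag{5.4}$$

**The Gaussian matrix.** At most $2\mathcal N$ singular values lie below $1/N$. Treating these separately gives
$$r_j\le\mathcal N\big[\log(1+N^{-2\epsilon}\rho^2)+N^{-2\epsilon}\big].$$
Since $\log(1+x^2)\le Cx^\gamma$, Lemma 10 yields
$$\mathbb E\,r_j(w)\le N^{-\theta+o(1)}\qquad(|w|\le3).\tag{5.5}$$
This proves (5.4) for $X^{\rm g}$.

**The general matrix.** Choose $\varphi\in C_c^\infty(3\mathbb D)$ with $0\le\varphi\le1$ and $\varphi=1$ on $2\mathbb D$. Define
$$I_1=N^{\theta/2}\sum_j\int_{\mathbb D}\big(L_j(w,2\eta)-L_j(w,\eta)\big)\,d^2w,\qquad
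I_2=N^{-\theta/10}\sum_j\frac1{2\pi}\int\Delta\varphi(w)L_j(w,\eta)\,d^2w .$$
For $X^{\rm g}$, both tend to zero in probability. For $I_1$, use (5.5) and $L_j(w,2\eta)-L_j(w,\eta)\le3r_j(w)$. For $I_2$, use Girko's formula, (5.5), and the assumption that the discs are microscopic.

Each $I_r$ has the form $\int L\,d\nu$ allowed in Proposition 5. Hence, also for $X$, we have $I_1,I_2\le1$ with probability tending to one. The rest of the argument is deterministic on this event.

First,
$$\min(r_j,1)\le3\big(L_j(\cdot,2\eta)-L_j(\cdot,\eta)\big).$$
If every $s_k\ge\eta$, this follows termwise. Otherwise the difference on the right is at least $\frac12\log\frac52>\frac13$. Thus
$$\int_{\mathbb D}\min(r_j,1)\le3N^{-\theta/2}.\tag{5.6}$$

By Cauchy–Binet, $\det(Y^*Y+\eta^2)$ is a sum of squared moduli of polynomials in $\zeta$. Its logarithm is therefore subharmonic, and $\mu_j=(2\pi)^{-1}\Delta L_j(\cdot,\eta)$ is a positive measure. The bound $I_2\le1$ gives $\mu_j(2\mathbb D)\le N^{\theta/10}$.

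The potential
$$p_j(w)=\int_{2\mathbb D}\log\frac4{|w-w'|}\,d\mu_j(w')$$
is nonnegative on $2\mathbb D$, and $\|p_j\|_{L^2(\mathbb D)}\le CN^{\theta/10}$. The function $h_j=r_j+p_j$ is nonnegative and superharmonic on $2\mathbb D$, because $\Delta h_j=-\Delta L_j(\cdot,0)\le0$ there.

Every nonnegative superharmonic function on $2\mathbb D$ satisfies the weak Harnack inequality
$$\|h\|_{L^2(\mathbb D)}\le C\inf_{\mathbb D}h .$$
Indeed, it holds for positive harmonic functions, and uniformly for the Green functions of $2\mathbb D$. The Riesz decomposition gives the general case.

By (5.6) and the bound on $p_j$, some point of $\mathbb D$ has $r_j\le1$ and $p_j\le CN^{\theta/10}$. Hence $\|r_j\|_{L^2(\mathbb D)}\le CN^{\theta/10}$. Finally,
$$\int_{\mathbb D}r_j\le\int_{\mathbb D}\min(r_j,1)+\big|\{w\in\mathbb D:r_j>1\}\big|^{1/2}\|r_j\|_{L^2(\mathbb D)}\le CN^{-\theta/4+\theta/10}.$$
This proves (5.4), and with it Theorem 1. ∎

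## 6. Proof of Corollary 3

Set $w_i=(\lambda_i-z)/\ell$. In (a), take $(z,\ell)=(\lambda_0,1/(N\varrho))$. In (b), take $(z,\ell)=(1+\tau,N^{-2/3})$.

In (a), the Gaussian process converges to the determinantal process with kernel $K_\sigma$ [ACV, Theorem 3; BL1, Section 1.3]. In (b), it converges to Bender's process, up to a constant vertical rescaling, and the rightmost real part of that process has law $F_\sigma$ [Be]. By Corollary 2, the same limits hold for $X$. To pass to real parts, we must exclude distant points in an unbounded strip or half-plane.

The mean eigenvalue density of $X^{\rm g}$ at $x+iy$ is [BL1, Section 1.3]
$$\frac{N}{\pi\sqrt{1-\tau^2}}\,e^{-\frac{Nx^2}{1+\tau}-\frac{Ny^2}{1-\tau}}\sum_{k<N}\frac{(\tau/2)^k}{k!}\Big|H_k\Big(\sqrt{\tfrac N{2\tau}}(x+iy)\Big)\Big|^2,$$
where $H_k$ are the Hermite polynomials. Use $\tau^k\le\tau^{-N}\tau^{2k}$, extend the sum to infinity, and apply Mehler's formula. With $h=-\log\tau$, the density is at most
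$$\frac N{\pi(1-\tau^2)}\exp\Big(N\Big[h-\frac{x^2\tanh h}{(1+\tau)^2}-\frac{y^2}{1-\tau^2}\Big]\Big).$$
In (a), $Nh=O(1)$. In (b), $N(h-\tanh h)=O(1)$. The Gaussian intensity in the variable $w$ is therefore bounded, respectively, by
$$Ce^{-c(\Im w)^2}\qquad\text{and}\qquad Ce^{-c_N\Re w-c(\Im w)^2},\quad c_N\to\sigma^2 .\tag{6.1}$$

Fix $s>0$. Let $\Omega=\{|\Re w|\le s\}$ in (a), and $\Omega=\{\Re w\ge-s\}$ in (b). The norm bounds for the Hermitian and anti-Hermitian parts of $X$ give, w.o.p.,
$$|\Im\lambda_i|\le C\sqrt{1-\tau},\qquad\Re\lambda_i\le2+N^{-1/2}.$$
Thus every $w_i\in\Omega$ satisfies $|w_i|\le N^{-1/7}/\ell$.

For $K\ge20s$, cover $\Omega\cap\{K\le|w|\le N^{-1/7}/\ell\}$ by $O(\log N)$ discs $D(u_j,|u_j|/20)$ centred in this set. The larger discs $D(u_j,3|u_j|/10)$ lie in $\{|w|\ge K/2\}$. They also lie in the sector $\{|\Re w|\le|w|/2\}$ in (a), and in $\{\Re w\ge-|w|/2\}$ in (b). By (6.1), their union contains on average at most $\varepsilon(K)$ Gaussian points, where $\varepsilon(K)\to0$ as $K\to\infty$.

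The discs $D(u_j,|u_j|/10)$, returned to the original scale, are therefore microscopic with $\kappa=1/8$. Apply Theorem 1 with $F(x)=\min(|x|,1)$, taking each $f_j$ to be a fixed nonnegative bump equal to one on $\frac12\mathbb D$. This gives
$$\limsup_{N\to\infty}\mathbb P\big(\text{some }w_i\in\Omega\text{ has }|w_i|\ge K\big)\le\varepsilon(K).$$
The real parts of the points in $\Omega$ thus converge in law to those of the limiting process. Its correlation measures are absolutely continuous, so (b) and the first limit in (a) follow.

In (a), the limiting real parts form a simple stationary process with gap probability $E_\sigma$. By the Palm–Khinchin formula, the intensity of points followed by a gap longer than $s$ is $-E_\sigma'(s)=1-\wp(s,\sigma)$. The number of such points in $[0,1]$ is at most $1+1/s$, and it is almost surely continuous at the limiting configuration. Its expectation therefore converges. ∎
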